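\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathrm{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Fill}{\operatorname{Fill}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The isoperimetric problem for curves in $\HH^1$]{The isoperimetric problem for curves in $\HH^1$: sharp filling inequalities and Dehn functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
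We solve the isoperimetric problem for curves in the sub-Riemannian Heisenberg group $\HH^1$. The least horizontal area of a disc spanning a closed horizontal curve of length $L$ is at most $L^3/(36\varpi^2)$, where $\varpi$ is the lemniscate constant. Equality holds only for the lifts of Bernoulli's lemniscate, that is, for the finite $\R$-circles of complex hyperbolic geometry. For the crystalline norm $\ell^1$ the sharp constant is $1/256$, and the extremal curve is a figure eight made of two squares. No regularity or symmetry is assumed. We also determine the leading terms of the Dehn functions of the Riemannian and of the discrete Heisenberg group. The latter is asymptotic to $n^3/256$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\gamma$ be a closed curve of length $L$ in $\R^n$. The least area of a disc spanning $\gamma$ is at most $L^2/(4\pi)$, and only planar circles attain this bound. Almgren \cite{Alm86} extended the statement to cycles of every dimension and codimension, the extremals being round spheres.

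In this paper we prove the corresponding sharp inequality for curves in the Heisenberg group $\HH^1$. We use the coordinates of \cite{FMRS}: points are pairs $(\xi,z)$ with $\xi=(x,y)\in\R^2$ and $z\in\R$, and
\[
(\xi,z)*(\xi',z')=\big(\xi+\xi',z+z'+\omega(\xi,\xi')\big),\qquad \omega(\xi,\xi')=\tfrac12(xy'-x'y).
\]
The left-invariant form $\Theta=dz-\omega(\xi,d\xi)$ vanishes on $X=\partial_x-\frac y2\partial_z$ and $Y=\partial_y+\frac x2\partial_z$. A Lipschitz curve $\gamma=(\xi,z)$ is \emph{horizontal} if $\Theta(\dot\gamma)=0$ almost everywhere. Here and below, Lipschitz refers to the Euclidean metric of $\R^3$.

Given a norm $\psi$ in $\R^2$, the \emph{length} of a horizontal curve and the \emph{horizontal area} of a Lipschitz surface $u(s,t)=(\xi(s,t),z(s,t))$ are
\begin{equation}\label{eq:area}
L(\gamma)=\int\psi(\dot\xi)\,ds,\qquad
\cA(u)=\iint\psi\big(\Theta(u_t)\,\xi_s-\Theta(u_s)\,\xi_t\big)\,ds\,dt .
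\end{equation}
Write $\xi^\perp=(-y,x)$ and let $\phi$ be the norm whose dual satisfies $\psi(\xi)=\phi^*(\xi^\perp)$. For an embedded surface, $\cA$ is the integral that represents the sub-Finsler $\phi$-perimeter in \cite[Proposition~2.2]{FMRS}, and $\psi$ is the norm denoted there by $\phi^\dagger$. When $\psi=|\cdot|$ is the Euclidean norm, $L$ and $\cA$ are the usual sub-Riemannian length and area.

There are two isoperimetric problems in $\HH^1$. The first compares the area of a closed surface with the enclosed volume, and is the subject of Pansu's conjecture \cite{P82}. It was solved among sets of class $\C^2$ by Ritor\'e and Rosales \cite{RR08} and, for norms which are $\C^2$ together with their duals, by Franceschi, Monti, Righini and Sigalotti \cite{FMRS}; see also \cite{PR}. A proof of Pansu's conjecture has recently been given by Chen, Kao and Lien \cite{CKL1,CKL2}.

The second problem compares the length of a closed horizontal curve $\gamma$ with its \emph{filling area}
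\[
\Fill(\gamma)=\inf\big\{\cA(u): u \text{ is a Lipschitz disc with boundary }\gamma\big\}.
\]
The optimal inequality has the form $\Fill(\gamma)\le CL(\gamma)^3$. In its Riemannian and combinatorial versions, this is the cubic isoperimetric inequality of Thurston and Gersten \cite{E92,Ge92}, a basic example in geometric group theory. We refer to \cite{Gr96} for filling problems in Carnot--Carath\'eodory spaces, to \cite{Pa04} for the Plateau problem in $\HH^1$, and to \cite{All98,Y} for the orders of the filling functions of higher Heisenberg groups. To our knowledge, neither the best constant $C$ nor the extremal curves were known for any norm.

Let
\[
\varpi=2\int_0^1\frac{dr}{\sqrt{1-r^4}}=2.62205\ldots
\]
be the lemniscate constant. \emph{Bernoulli's lemniscate} is the figure eight with polar equation $r^2=\cos2\theta$. It has length $2\varpi$ and encloses zero signed area, so it lifts to a closed horizontal curve. Our main result is the following.

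\begin{theorem}\label{thm:main}
Let $\psi$ be the Euclidean norm. Every closed horizontal curve $\gamma$ in $\HH^1$ satisfies
\begin{equation}\label{eq:main}
\Fill(\gamma)\le\frac{L(\gamma)^3}{36\varpi^2}.
\end{equation}
A nonconstant curve attains equality if and only if, up to reparametrization and a similarity of the plane, its projection is Bernoulli's lemniscate run once.
\end{theorem}

The lifts of lemniscates are the finite $\R$-circles, namely the bounded curves in $\HH^1$ that arise as boundaries at infinity of totally real geodesic planes in the complex hyperbolic plane \cite[Chapter~4]{Go99}. They thus take the place of round circles in the Euclidean inequality.

The proof of Theorem~\ref{thm:main} is completed in Section~\ref{s:class}. As in Steiner's argument for the planar problem, we halve the curve by a chord, here a horizontal one. We then prove a sharp estimate for arcs, in terms of their length and the length of their chord. As in \cite{Alm86}, we consider a worst arc and use its first variation; in $\HH^1$ this bounds the \emph{derivative} of the curvature. The key step, in Section~\ref{s:ends}, shows that such an arc has equal tangents at its two ends. It can then be shortened along a family of horizontal chords, and the area swept by the chords gives the sharp constant. We never need the existence or the regularity of an area-minimizing disc.

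We also solve the problem for the crystalline norm $\ell^1(x,y)=|x|+|y|$. Let $\mathcal S$ be the closed polygon with consecutive vertices
\[
(-1,0),\quad(1,0),\quad(1,1),\quad(0,1),\quad(0,-1),\quad(-1,-1).
\]
It runs around the squares $[0,1]^2$ and $[-1,0]^2$ in opposite senses.

\begin{theorem}\label{thm:cryst}
Let $\psi=\ell^1$. Every closed horizontal curve $\gamma$ in $\HH^1$ satisfies
\[
\Fill(\gamma)\le\frac{L(\gamma)^3}{256}.
\]
A nonconstant curve attains equality if and only if, up to reparametrization, a dilation and an isometry of $(\R^2,\ell^1)$, its projection is $\mathcal S$.
\end{theorem}

Consider now the discrete Heisenberg group with its standard presentation
\begin{equation}\label{eq:pres}
G=\big\langle a,b\ \big|\ [a,[a,b]],\ [b,[a,b]]\big\rangle .
\end{equation}
For a word $w$ that is trivial in $G$, let $\Area(w)$ be the least number of conjugates of relators and their inverses whose product is freely equal to $w$. The \emph{Dehn function} $\delta_G(n)$ is the maximum of $\Area(w)$ over trivial words of length at most $n$. Similarly, for the Riemannian metric $dx^2+dy^2+\Theta^2$, let $\delta_{\rm Nil}(L)$ be the supremum, over Lipschitz loops of length at most $L$, of the infimal Riemannian area of a spanning Lipschitz disc. Both functions have cubic order. We find their leading terms.

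\begin{theorem}\label{thm:dehn}
We have
\[
\lim_{n\to\infty}\frac{\delta_G(n)}{n^3}=\frac1{256},\qquad
\lim_{L\to\infty}\frac{\delta_{\rm Nil}(L)}{L^3}=\frac1{36\varpi^2}.
\]
\end{theorem}

For the isoperimetric problem for finite \emph{sets} in nilpotent groups, the passage to a continuum constant is studied in \cite{Mu}. Our upper bounds use specific features of the two norms above, and we do not determine the sharp filling constant for a general norm.

\subsection{Structure of the paper}
In Section~\ref{s:area} we estimate the area between two curves, for any norm. In Section~\ref{s:cal} we bound from below the filling areas of the two model curves by calibration. Sections~\ref{s:fv}--\ref{s:class} concern the Euclidean norm: we obtain extremal arcs and their first variation in Section~\ref{s:fv}, study their end tangents in Section~\ref{s:ends}, and prove Theorem~\ref{thm:main} in Section~\ref{s:class}. Section~\ref{s:cr} contains the proof of Theorem~\ref{thm:cryst}, and Section~\ref{s:dehn} that of Theorem~\ref{thm:dehn}.

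\section{Horizontal area of spanning discs}\label{s:area}

In this section $\psi$ is any norm. A \emph{null loop} is a closed Lipschitz curve $\xi$ in $\R^2$ whose signed area $\oint\omega(\xi,\dot\xi)$ vanishes. Null loops are exactly the projections of closed horizontal curves. The lift is unique up to a vertical translation, so we may write $\Fill(\xi)$ and $L(\xi)$. The filling area is invariant under the isometries of $(\R^2,\psi)$ and homogeneous of degree $3$ under dilations.

We use the following consequences of gluing. If two curves bound a Lipschitz annulus, their filling areas differ by at most its area. In particular, $\Fill$ does not change under reparametrization or under the insertion of a path followed by its reverse, since these operations are realized by homotopies with one-dimensional image. If a segment cuts a null loop into two null loops, its filling area is at most the sum of theirs.

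\begin{lemma}\label{l:interp}
Let $\gamma_0=(\xi_0,z_0)$ be a horizontal curve and $\gamma_1=(\xi_1,z_1)$ a Lipschitz curve on the same interval. Put $(\eta,\zeta)=\gamma_0^{-1}*\gamma_1$ and
\[
u(s,t)=\gamma_0(s)*(t\eta(s),t\zeta(s)),\qquad t\in[0,1].
\]
Then $\dot\zeta=\omega(\eta,\dot\xi_0+\dot\xi_1)+\Theta(\dot\gamma_1)$ and
\begin{equation}\label{eq:interp}
\cA(u)\le\int\Big(|\zeta|\,\frac{\psi(\dot\xi_0)+\psi(\dot\xi_1)}2+\frac{\psi(\eta)|\omega(\eta,\dot\eta)|}6+\frac{\psi(\eta)|\Theta(\dot\gamma_1)|}2\Big)ds .
\end{equation}
\end{lemma}

\begin{proof}
We have $u=(\xi_0+t\eta,\ z_0+t\zeta+t\omega(\xi_0,\eta))$, whence
\[
\Theta(u_t)=\zeta,\qquad \Theta(u_s)=t\big(\dot\zeta-2\omega(\eta,\dot\xi_0)\big)-t^2\omega(\eta,\dot\eta).
\]
Taking $t=1$ gives the formula for $\dot\zeta$. It follows that $\Theta(u_s)=t\Theta(\dot\gamma_1)+t(1-t)\omega(\eta,\dot\eta)$. Now insert these expressions into \eqref{eq:area}, use the triangle inequality and integrate in $t$.
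\end{proof}

\begin{corollary}\label{c:lip}
Let $\xi$ and $\xi+\eta$ be null loops and let $\zeta$ be any primitive of $\omega(\eta,2\dot\xi+\dot\eta)$. Then
\begin{equation}\label{eq:lip}
|\Fill(\xi+\eta)-\Fill(\xi)|\le\oint|\zeta|\Big(\psi(\dot\xi)+\frac{\psi(\dot\eta)}2\Big)+\frac16\oint\psi(\eta)|\omega(\eta,\dot\eta)|.
\end{equation}
Moreover, $\Fill\le CL^3$ for some constant $C$. If equi-Lipschitz null loops $\xi_j$ converge uniformly to $\xi$, then $\xi$ is a null loop and $\Fill(\xi_j)\to\Fill(\xi)$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{l:interp} to the two lifts; a vertical translation of one of them adds a constant to $\zeta$. The cubic bound follows by comparing $\xi$ with a constant loop. The signed area passes to the limit because $\dot\xi_j\to\dot\xi$ weakly$^*$, and the last claim follows from \eqref{eq:lip}.
\end{proof}

\section{Calibration of the model curves}\label{s:cal}

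Let $V=(V_1,V_2):\HH^1\to\R^2$ be smooth, with $\psi^*(V)\le1$ and $XV_2=YV_1$. Since $d\Theta=-dx\wedge dy$, the form
\[
\Omega_V=\Theta\wedge(V_1\,dx+V_2\,dy)
\]
is closed, and $|\int_u\Omega_V|\le\cA(u)$ by \eqref{eq:area}. By Stokes' theorem,
\begin{equation}\label{eq:cal}
\Fill(\gamma)\ge\Big|\int_u\Omega_V\Big|\quad\text{for any Lipschitz disc $u$ with boundary $\gamma$.}
\end{equation}
For the lemniscate we obtain $V$ from a foliation of $\HH^1$ by horizontal lines, in the spirit of the calibrations of \cite{BSV07}.

\begin{proposition}\label{p:lem}
For the Euclidean norm, Bernoulli's lemniscate has filling area $2\varpi/9=(2\varpi)^3/(36\varpi^2)$.
\end{proposition}

\begin{proof}
On the convex domain $\{|\theta|\le\pi/4,\ r^2\le\cos2\theta\}$ define
\[
u(\theta,r)=\big(r\cos\theta,\ r\sin\theta,\ \tfrac14\sin2\theta\big).
\]
We have $\Theta(u_r)=0$ and $\Theta(u_\theta)=\frac12(\cos2\theta-r^2)$. Thus the boundary of $u$ is a horizontal lift of the lemniscate. An integration by parts gives
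\begin{equation}\label{eq:int}
\int_0^1\frac{r^4\,dr}{\sqrt{1-r^4}}=\frac\varpi6,
\end{equation}
and therefore $\cA(u)=\frac23\int_{-\pi/4}^{\pi/4}(\cos2\theta)^{3/2}\,d\theta=2\varpi/9$.

Choose increasing diffeomorphisms $Z_j:(-\pi/2,\pi/2)\to\R$ converging to $\frac14\sin2\theta$ uniformly on $[-\pi/4,\pi/4]$. Put $w=z+xy/2$. The equation
\[
w=Z_j(\theta_j)+\tfrac12x^2\tan\theta_j
\]
defines a smooth function $\theta_j(x,w)$ on $\HH^1$, with $\partial_x\theta_j+x\tan\theta_j\,\partial_w\theta_j=0$. Since $Xw=0$ and $Yw=x$, this means that $V^j=(\cos\theta_j,\sin\theta_j)$ satisfies $XV^j_2=YV^j_1$.

At the point $u(\theta,r)$ we have $w=\frac14\sin2\theta+\frac12x^2\tan\theta$. For fixed $x$, the right-hand side is strictly increasing in $\theta\in[-\pi/4,\pi/4]$. Hence $\theta_j(u(\theta,r))\to\theta$ for $|\theta|<\pi/4$, and
\[
\int_u\Omega_{V^j}=\iint\tfrac12(\cos2\theta-r^2)\cos(\theta_j-\theta)\,d\theta\,dr\longrightarrow\cA(u).
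\]
The claim follows from \eqref{eq:cal}.
\end{proof}

For a closed planar curve $\xi$ with winding number function $\operatorname{wind}_\xi$, set
\begin{equation}\label{eq:I}
I(\xi)=\iint_{\R^2}(x+y)\operatorname{wind}_\xi(x,y)\,dx\,dy .
\end{equation}

\begin{proposition}\label{p:sq}
For $\psi=\ell^1$ we have $\Fill(\mathcal S)\ge I(\mathcal S)=2=L(\mathcal S)^3/256$.
\end{proposition}

\begin{proof}
For $V=(1,1)$ we have $\Omega_V=-d\big((x+y)\Theta\big)-(x+y)\,dx\wedge dy$. Its integral over a disc with horizontal boundary is minus the value of $I$ on the projected boundary. Each square contributes $1$ to $I(\mathcal S)$, and $L(\mathcal S)=8$.
\end{proof}

\begin{remark}
These lower bounds hold for spanning Lipschitz chains as well. The constants in Theorems~\ref{thm:main} and~\ref{thm:cryst} therefore remain sharp if discs are replaced by oriented surfaces of arbitrary topology.
\end{remark}

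\section{Existence and first variation of extremal arcs}\label{s:fv}

From here to the end of Section~\ref{s:class}, $\psi$ is the Euclidean norm.

\subsection{Admissible arcs}
A Lipschitz arc $\xi$ in $\R^2$ is \emph{admissible} if it forms a null loop together with its chord. Equivalently, the endpoints of its lift are joined by a horizontal segment. We denote by $F(\xi)$ the filling area of this null loop, by $\ell$ the length of the arc, and by $d$ the length of the chord.

\begin{lemma}\label{l:half}
Every null loop of length $L$ is the concatenation of two admissible arcs $\xi_1,\xi_2$ of length $L/2$, and its filling area is at most $F(\xi_1)+F(\xi_2)$.
\end{lemma}

\begin{proof}
Parametrize the loop by arclength, and let $A(s)$ be the signed area enclosed by its restriction to $[s,s+L/2]$ and the corresponding chord. Then $A$ is continuous and $A(s)+A(s+L/2)=0$, so $A$ has a zero.
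\end{proof}

We now define a function $\Phi(\ell,d)$, for $0\le d\le\ell$, which will bound $F$. If $d\le2\ell/\varpi$, we set
\[
\Phi(\ell,d)=\frac{\ell^3}{9\varpi^2}.
\]
If $2\ell/\varpi\le d<\ell$, there is a unique $R=R(\ell,d)\ge d$ such that
\begin{equation}\label{eq:R}
\ell=\int_0^d\frac{R^2\,dr}{\sqrt{R^4-r^4}},
\end{equation}
because the integral decreases from $\varpi d/2$ to $d$ as $R$ increases from $d$ to $\infty$. We set
\begin{equation}\label{eq:Phi}
\Phi(\ell,d)=\frac1{12}\int_0^d\frac{r^4\,dr}{\sqrt{R^4-r^4}}=\frac1{12}\Big(R^2\ell-\int_0^d\sqrt{R^4-r^4}\,dr\Big).
\end{equation}
The two definitions agree for $d=2\ell/\varpi$, where $R=d$, by \eqref{eq:int}. Finally, $\Phi(\ell,\ell)=0$.

\begin{lemma}\label{l:Phi}
The function $\Phi$ is continuous and homogeneous of degree $3$. For $d<\ell$ it is positive and of class $\C^1$, with $\Phi_\ell>0$ and $\Phi_d\le0$. We have $\Phi_d<0$ if and only if $d>2\ell/\varpi$, and
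\begin{equation}\label{eq:HJ}
q:=\sqrt{\Phi_\ell^2-\Phi_d^2}=\max\Big\{\frac{d^2}{12},\frac{\ell^2}{3\varpi^2}\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:R}, the last expression in \eqref{eq:Phi} is stationary with respect to $R$. Hence, for $2\ell/\varpi<d<\ell$,
\begin{equation}\label{eq:grad}
\Phi_\ell=\frac{R^2}{12},\qquad\Phi_d=-\frac{\sqrt{R^4-d^4}}{12}.
\end{equation}
On the line $d=2\ell/\varpi$ these values match the derivatives $\ell^2/(3\varpi^2)$ and $0$ of the first definition. As $d\to\ell$ we have $R\to\infty$ and $\Phi\to0$. All the claims follow.
\end{proof}

\subsection{Existence}
For $\eps\ge0$ let $\Phi^\eps=\Phi+\eps\ell^3$.

\begin{definition}
Let $\eps\ge0$ and $M\ge1$ be such that
\begin{equation}\label{eq:H}
F(\xi)\le M\Phi^\eps(\ell,d)\quad\text{for every admissible arc }\xi.
\end{equation}
An admissible arc is \emph{$(\eps,M)$-extremal} if $F(\xi)=M\Phi^\eps(\ell,d)>0$.
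\end{definition}

\begin{proposition}\label{p:ex}
If some admissible arc satisfies $F>\Phi$, then there is an $(\eps,M)$-extremal arc with $\eps>0$ and $M>1$.
\end{proposition}

\begin{proof}
For small $\eps>0$, the supremum $M$ of $F/\Phi^\eps$ over nonconstant admissible arcs is greater than $1$. It is finite by Corollary~\ref{c:lip}. Take a maximizing sequence of unit-speed arcs on $[0,1]$ starting at the origin. A subsequence converges uniformly to an admissible arc $\xi$ of length $\ell\le1$. By Corollary~\ref{c:lip} and the monotonicity of $\Phi^\eps$ in $\ell$,
\[
F(\xi)=M\Phi^\eps(1,d)\ge M\Phi^\eps(\ell,d).
\]
Since $\Phi^\eps(1,d)>0$, the arc $\xi$ is extremal.
\end{proof}

\begin{lemma}\label{l:chord}
An $(\eps,M)$-extremal arc satisfies $0.587\,\ell<d<\ell$.
\end{lemma}

\begin{proof}
A segment has $F=0$, so $d<\ell$. As $2/\varpi>0.76$, we may assume $d\le2\ell/\varpi$. Put $K=M(\eps+1/(9\varpi^2))$, so that $F(\xi)=K\ell^3$. By \eqref{eq:H} and Lemma~\ref{l:half}, every null loop of length $L$ has filling area at most $KL^3/4$. Applying this to $\xi$ and its chord gives $4\ell^3\le(\ell+d)^3$. Finally, $4^{1/3}-1>0.587$.
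\end{proof}

\subsection{First variation}
Let $\xi:[0,\ell]\to\R^2$ be an $(\eps,M)$-extremal arc parametrized by arclength. We may assume that $\xi(0)=0$ and $\xi(\ell)=(d,0)$. Define
\[
\lambda=M\Phi^\eps_\ell(\ell,d),\qquad\mu=-M\Phi^\eps_d(\ell,d).
\]
By Lemma~\ref{l:Phi} there is $\alpha\in(0,\pi/2]$ such that
\begin{equation}\label{eq:alpha}
\lambda\cos\alpha=\mu,\qquad\lambda\sin\alpha\ge Mq,
\end{equation}
and $\alpha<\pi/2$ if and only if $d>2\ell/\varpi$.

\begin{proposition}\label{p:fv}
We have $\dot\xi=(\cos\theta,\sin\theta)$ with $\theta\in\C^{1,1}([0,\ell])$, and
\[
|\ddot\theta|\le1/\lambda\quad\text{a.e.},\qquad\cos\theta(0)=\cos\theta(\ell)=\cos\alpha .
\]
\end{proposition}

\begin{proof}
Let $\mathcal V$ be the space of Lipschitz maps $\eta=(\eta_1,\eta_2):[0,\ell]\to\R^2$ with $\eta_2(0)=\eta_2(\ell)=0$. For $\eta\in\mathcal V$ set
\[
\zeta_\eta(s)=2\int_0^s\omega(\eta,\dot\xi),\qquad
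\Lambda(\eta)=\lambda\int_0^\ell\langle\dot\xi,\dot\eta\rangle-\mu\big(\eta_1(\ell)-\eta_1(0)\big).
\]
The signed area enclosed by $\xi+\eta$ and its chord is $\zeta_\eta(\ell)+\int\omega(\eta,\dot\eta)$. Fix $\eta_0\in\mathcal V$ with $\zeta_{\eta_0}(\ell)\ne0$. If $\zeta_\eta(\ell)=0$, the implicit function theorem gives admissible arcs
\[
\xi_\tau=\xi+\tau\eta+O(\tau^2)\,\eta_0 .
\]

Apply \eqref{eq:lip} to the corresponding null loops, with the chords parametrized affinely and $\zeta(0)=0$. The chords lie on the $x$-axis and contribute nothing. We get
\[
F(\xi_\tau)\ge F(\xi)-|\tau|\int_0^\ell|\zeta_\eta|-O(\tau^2).
\]
On the other hand, \eqref{eq:H} and the extremality of $\xi$ give $F(\xi_\tau)\le F(\xi)+\tau\Lambda(\eta)+o(\tau)$. Since $\tau$ may have either sign,
\[
|\Lambda(\eta)|\le\int_0^\ell|\zeta_\eta|\qquad\text{whenever }\zeta_\eta(\ell)=0.
\]

By the Hahn--Banach theorem, there are a function $g$ with $|g|\le1$ and a constant $\kappa_0$ such that $\Lambda(\eta)=\int g\zeta_\eta+\kappa_0\zeta_\eta(\ell)$ for all $\eta\in\mathcal V$. The function $\kappa(s)=\kappa_0+\int_s^\ell g$ is $1$-Lipschitz, and
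\[
\Lambda(\eta)=2\int_0^\ell\kappa\,\omega(\eta,\dot\xi)=-\int_0^\ell\kappa\langle\eta,\dot\xi^\perp\rangle .
\]
Compactly supported $\eta$ give $\lambda\ddot\xi=\kappa\dot\xi^\perp$, that is, $\dot\theta=\kappa/\lambda$. The boundary terms for general $\eta$ then give $\lambda\cos\theta(0)=\lambda\cos\theta(\ell)=\mu$.
\end{proof}

\section{End tangents of extremal arcs}\label{s:ends}

By Proposition~\ref{p:fv}, the end tangents of an extremal arc are either equal or mirror images with respect to the chord. In this section we exclude the second possibility.

We use two elementary estimates. If $|\ddot\theta|\le c$ and $\bar\theta$ is the affine function agreeing with $\theta$ at $s_1$ and $s_2$, then
\begin{equation}\label{eq:E1}
|\theta(s)-\bar\theta(s)|\le\frac c2(s-s_1)(s_2-s),\qquad s\in[s_1,s_2].
\end{equation}
If $f(0)=f(1)=0$ and $-b\le\dot f\le a$, with $a,b>0$, then
\begin{equation}\label{eq:E2}
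\int_0^1|f|\le\frac{ab}{2(a+b)}.
\end{equation}
Indeed, on each component of $\{f\ne0\}$, the graph of $|f|$ lies below a triangle whose sides have slopes $a$ and $b$ in absolute value.

\begin{lemma}\label{l:key}
Let $\xi=(x,y):[0,1]\to\R^2$ join $0$ to $(d,0)$, with $\dot\xi=(\cos\theta,\sin\theta)$ and $\theta\in\C^{1,1}$. Let $\alpha\in(0,\pi/2]$ and assume that
\[
\theta(0)=\alpha,\qquad\theta(1)\in-\alpha+2\pi\Z,\qquad|\ddot\theta|\le c:=21\sin\alpha .
\]
Assume also that $d\ge0.587$, and that $d\ge0.76$ if $\alpha<\pi/2$. Then $\xi$ is not admissible.
\end{lemma}

\begin{proof}
We show that $\xi$ and its chord form a Jordan curve. The signed area of such a curve is not zero.

\emph{Step 1: $\theta(1)=-\alpha$.} Write $\theta(1)-\theta(0)=2\pi j-2\alpha$ and put $f(s)=x(s)-sd$. Since $\int_0^1\dot\theta\cos\theta=-2\sin\alpha$, an integration by parts gives
\[
(2\pi j-2\alpha)d+2\sin\alpha=-\int_0^1\dot\theta\,(\cos\theta-d)=\int_0^1\ddot\theta f .
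\]
We have $-(1+d)\le\dot f\le1-d$, so by \eqref{eq:E2}
\begin{equation}\label{eq:turn}
\big|(2\pi j-2\alpha)d+2\sin\alpha\big|\le\frac{21}4(1-d^2).
\end{equation}
Suppose that $j\ne0$. If $\alpha=\pi/2$, the left-hand side is at least $\min\{\pi d+2,\ 3\pi d-2\}>3.5$, while the right-hand side is less than $3.45$. If $\alpha<\pi/2$, the left-hand side is at least $\min\{\pi d,\ 2\pi d-2\}>2.3$, while the right-hand side is less than $2.22$. Both cases are impossible, so $j=0$.

\emph{Step 2: $y>0$ on $(0,1)$.} Otherwise $y$ attains its minimum at an interior point $s_0$, with $y(s_0)\le0$. The hypotheses are invariant under $\xi(s)\mapsto(d-x(1-s),y(1-s))$, so we may assume $s_0\le1/2$. We have $\sin\theta(s_0)=0$. By Step 1 and \eqref{eq:E1},
\[
-\pi<-\tfrac{21}8\le\theta(s_0)\le\tfrac\pi2+\tfrac{21}8<2\pi,
\]
hence $\theta(s_0)\in\{0,\pi\}$.

Apply \eqref{eq:E1} on $[0,s_0]$. The sine is $1$-Lipschitz, and concave on $[0,\pi]$. For $t\in[0,1]$ we therefore have
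\[
\sin\theta(ts_0)\ge\sin\big((1-t)\alpha+t\theta(s_0)\big)-\frac{cs_0^2}2\,t(1-t)\ge(1-t)\sin\alpha-\frac c8\,t(1-t).
\]
Integrating in $t$ gives $y(s_0)/s_0\ge(\frac12-\frac{21}{48})\sin\alpha>0$, a contradiction.

\emph{Step 3: $\xi$ is injective.} Suppose that $\xi(s_1)=\xi(s_2)$ with $T=s_2-s_1>0$. Deleting this loop leaves a path from $0$ to $(d,0)$, so $T\le1-d\le0.413$. Let $\Delta=\theta(s_2)-\theta(s_1)$, and let $f$ be the primitive of $\mathbf 1_{[s_1,s_2]}-T$ vanishing at $0$ and $1$. Then $\Delta=-2\alpha T-\int_0^1\ddot\theta f$, and \eqref{eq:E2} gives
\[
|\Delta|\le T\big(\pi+\tfrac{21}2(1-T)\big)<4.
\]
Comparing $\theta$ with its affine interpolant on $[s_1,s_2]$ by \eqref{eq:E1}, we obtain
\[
0=\frac1T\Big|\int_{s_1}^{s_2}e^{i\theta}\Big|\ge\frac{\sin(\Delta/2)}{\Delta/2}-\frac{cT^2}{12}\ge\frac{\sin2}2-\frac{21\cdot0.413^2}{12}>0.45-0.3,
\]
where the quotient is read as $1$ if $\Delta=0$. This contradiction completes the proof.
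\end{proof}

\begin{corollary}\label{c:ends}
Every $(\eps,M)$-extremal arc satisfies $\dot\xi(0)=\dot\xi(\ell)$, and this vector makes the angle $\alpha$ with the oriented chord.
\end{corollary}

\begin{proof}
After a dilation and a reflection we have $\ell=1$ and $\theta(0)=\alpha$. By Proposition~\ref{p:fv}, \eqref{eq:alpha} and \eqref{eq:HJ},
\[
|\ddot\theta|\le\frac1\lambda\le\frac{\sin\alpha}{q}\le3\varpi^2\sin\alpha<21\sin\alpha .
\]
Moreover $d>0.587$ by Lemma~\ref{l:chord}, and $d>2/\varpi>0.76$ if $\alpha<\pi/2$. Lemma~\ref{l:key} excludes $\theta(1)\in-\alpha+2\pi\Z$. Hence $\theta(1)\in\alpha+2\pi\Z$.
\end{proof}

\section{Classification of extremal curves}\label{s:class}

\subsection{Shortening an extremal arc}
Let $\xi$ be an $(\eps,M)$-extremal arc. The signed area $A(s_1,s_2)$ enclosed by $\xi|_{[s_1,s_2]}$ and its chord is of class $\C^1$, with
\[
\partial_{s_i}A=\omega\big(\xi(s_2)-\xi(s_1),\dot\xi(s_i)\big),\qquad i=1,2.
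\]
By Corollary~\ref{c:ends}, these two derivatives are equal and nonzero at $(0,\ell)$. The implicit function theorem gives a decreasing $\C^1$ function $\sigma$, defined for small $\tau\ge0$, such that $\sigma(0)=\ell$ and the arcs $\xi^\tau=\xi|_{[\tau,\sigma(\tau)]}$ are admissible. We have
\begin{equation}\label{eq:sigma}
\sigma'(\tau)=-1\qquad\text{whenever }\dot\xi(\tau)=\dot\xi(\sigma(\tau)),
\end{equation}
in particular at $\tau=0$. Put
\[
D(\tau)=\xi(\sigma(\tau))-\xi(\tau),\qquad d_\tau=|D(\tau)|,\qquad\ell_\tau=\sigma(\tau)-\tau .
\]
The horizontal chords of the lifted arcs sweep a ruled strip. This is the surface of Lemma~\ref{l:interp} with $\eta=D$ and $\zeta=0$. Gluing it to a disc spanning $\xi^\tau$ and its chord, we obtain
\begin{equation}\label{eq:strip}
F(\xi)\le F(\xi^\tau)+\frac16\int_0^\tau|D|\,|\omega(D,D')| .
\end{equation}

\begin{proposition}\label{p:M}
If an $(\eps,M)$-extremal arc exists, then $M=1$. Every such arc satisfies $d\ge2\ell/\varpi$.
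\end{proposition}

\begin{proof}
By Corollary~\ref{c:ends} and \eqref{eq:sigma}, at $\tau=0$ we have
\[
\ell_\tau'=-2,\qquad d_\tau'=-2\cos\alpha,\qquad|\omega(D,D')|=d\sin\alpha .
\]
Inequalities \eqref{eq:H} and \eqref{eq:strip} give
\[
M\Phi^\eps(\ell,d)-M\Phi^\eps(\ell_\tau,d_\tau)\le\frac\tau6\,d^2\sin\alpha+o(\tau).
\]
The left-hand side equals $2\tau(\lambda-\mu\cos\alpha)+o(\tau)=2\tau\lambda\sin^2\alpha+o(\tau)$. Together with \eqref{eq:alpha} and \eqref{eq:HJ}, this yields
\[
Mq\le\lambda\sin\alpha\le\frac{d^2}{12}\le q .
\]
Hence $M=1$ and $q=d^2/12$. The latter means that $d\ge2\ell/\varpi$.
\end{proof}

Propositions~\ref{p:ex} and~\ref{p:M} give the estimate for arcs.

\begin{corollary}\label{c:arcs}
Every admissible arc satisfies $F(\xi)\le\Phi(\ell,d)\le\ell^3/(9\varpi^2)$.
\end{corollary}

Thus \eqref{eq:H} holds with $\eps=0$ and $M=1$. In the rest of this section, \emph{extremal} means $(0,1)$-extremal. For such an arc, \eqref{eq:grad} gives
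\begin{equation}\label{eq:sin}
\sin\alpha=d^2/R^2,\qquad R=R(\ell,d).
\end{equation}

\begin{lemma}\label{l:prop}
If $\xi$ is extremal, then so is $\xi|_{[\tau,\ell-\tau]}$ for all small $\tau>0$.
\end{lemma}

\begin{proof}
We have $|D'|\le1-\sigma'=-\ell_\tau'$. Recall that $pv-p'v'\ge\sqrt{p^2-p'^2}\sqrt{v^2-v'^2}$ for $p\ge p'\ge0$ and $v\ge v'\ge0$. By this inequality and \eqref{eq:HJ},
\begin{align*}
-\frac{d}{d\tau}\Phi(\ell_\tau,d_\tau)&\ge\Phi_\ell|D'|-|\Phi_d|\,|d_\tau'|\\
&\ge\frac{d_\tau^2}{12}\sqrt{|D'|^2-(d_\tau')^2}=\frac16|D|\,|\omega(D,D')| .
\end{align*}
Now \eqref{eq:strip} gives $F(\xi^\tau)\ge\Phi(\ell_\tau,d_\tau)>0$ for small $\tau$, so $\xi^\tau$ is extremal. Its end tangents are equal by Corollary~\ref{c:ends}. Hence $\sigma(\tau)=\ell-\tau$ by \eqref{eq:sigma}.
\end{proof}

\subsection{The sharp inequality and its equality case}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
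By Lemma~\ref{l:half} and Corollary~\ref{c:arcs}, a null loop of length $L$ has filling area at most $2(L/2)^3/(9\varpi^2)$. This is \eqref{eq:main}. Lemniscates attain equality by Proposition~\ref{p:lem}.

Suppose that equality holds for a nonconstant loop, and let $\xi:[0,\ell]\to\R^2$ be either of the two halves given by Lemma~\ref{l:half}. Then $F(\xi)=\Phi(\ell,d)=\ell^3/(9\varpi^2)$. Thus $\xi$ is extremal and $d\le2\ell/\varpi$. By Proposition~\ref{p:M}, $d=2\ell/\varpi$.

Let $\tau_*\le\ell/2$ be maximal such that $\xi|_{[\tau,\ell-\tau]}$ is extremal for all $\tau<\tau_*$. By Lemma~\ref{l:prop}, $\tau_*>0$. Denote the quantities attached to these arcs by $\ell_\tau,d_\tau,\alpha_\tau,R_\tau$. By Corollary~\ref{c:ends} and \eqref{eq:sin},
\[
\ell_\tau'=-2,\qquad d_\tau'=-2\cos\alpha_\tau=-2\sqrt{1-d_\tau^4/R_\tau^4}.
\]
The function $d_\tau-2\ell_\tau/\varpi$ is nonnegative by Proposition~\ref{p:M}, and has derivative $4/\varpi$ at each of its zeros. It is therefore positive on $(0,\tau_*)$. Differentiating \eqref{eq:R} on this interval gives $R_\tau'=0$, and so $R_\tau=d$ by continuity.

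If $\tau_*<\ell/2$, then \eqref{eq:R} with $R=d$ gives $0<d_{\tau_*}<\ell_{\tau_*}$. The arc $\xi|_{[\tau_*,\ell-\tau_*]}$ is then extremal by Corollary~\ref{c:lip}, and Lemma~\ref{l:prop} contradicts the maximality of $\tau_*$. Hence $\tau_*=\ell/2$.

It follows that $\dot\xi(\tau)=\dot\xi(\ell-\tau)$ for all $\tau$. Thus $\xi$ is centrally symmetric about $\xi(\ell/2)$, which we now take as the origin. Let $(r,\varphi)$ be polar coordinates of $\xi(s)$ for $s>\ell/2$, with $\varphi=0$ at $s=\ell$, and put $r_0=d/2$. By \eqref{eq:sin},
\[
\dot r=\sqrt{1-r^4/r_0^4},\qquad r\dot\varphi=\pm r^2/r_0^2,
\]
where the sign is constant by continuity. Integrating, we find $r^2=r_0^2\cos2\varphi$.

So $\xi$ is one of the two centrally symmetric halves of the lemniscate whose tips are the endpoints of the chord. The same holds for the other half of the loop. The two halves are different, since otherwise the loop would retrace itself and have zero filling area. The loop is therefore this lemniscate run once.
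\end{proof}

\section{The crystalline norm}\label{s:cr}

In this section $\psi=\ell^1$, and loops are parametrized on $\R/\Z$. For a Lipschitz map $\eta:\R/\Z\to\R^2$, let
\[
\|\eta\|=\sup\psi(\eta)+\operatorname{ess\,sup}\psi(\dot\eta).
\]
If $\xi$ and $\xi+\eta$ are null loops, we set
\[
E(\eta)=\min\Big\{\oint|\zeta|\ :\ \dot\zeta=\omega(\eta,2\dot\xi+\dot\eta)\Big\}.
\]
A minimizing $\zeta$ vanishes somewhere. When $\psi(\dot\xi)\le1$ and $\|\eta\|\le1$, both $\zeta$ and $\dot\zeta$ are therefore $O(\|\eta\|)$.

The next proposition makes no reference to discs, so that it applies to words as well.

\begin{proposition}\label{p:cr}
Let $\xi$ be a null loop with $\psi(\dot\xi)=1$ a.e. Let $M\ge1/256$, and assume that for some constant $C$
\begin{equation}\label{eq:qmin}
M\big(1-L(\xi+\eta)^3\big)\le E(\eta)+C\|\eta\|^2
\end{equation}
for every null loop $\xi+\eta$ with $\|\eta\|\le1$. Then $M=1/256$, and $\xi$ is $\frac18\mathcal S$ up to an isometry of $(\R^2,\ell^1)$ and reparametrization.
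\end{proposition}

\begin{proof}
Put $c=1/(3M)$, so that $c\le256/3$.

\emph{Step 1: first variation.} Let $\eta$ and $\zeta$ be periodic Lipschitz maps with $\dot\zeta=2\omega(\eta,\dot\xi)$. As in Proposition~\ref{p:fv}, there are null loops $\xi+\tau\eta+O(\tau^2)\eta_0$. Letting $\tau\to0^+$ in \eqref{eq:qmin}, we get
\[
3M\oint\psi'(\dot\xi;\dot\eta)+\oint|\zeta|\ge0,
\]
where $\psi'$ is the one-sided directional derivative. The left-hand side is a continuous sublinear functional of $(\dot\eta,\zeta)\in L^1\times L^1$. By the Hahn--Banach theorem, there are measurable $p$ and $g$, with $p\in\partial\psi(\dot\xi)$ and $|g|\le1$ a.e., such that
\[
3M\oint\langle p,\dot\eta\rangle=\oint g\zeta
\]
for all such pairs $(\eta,\zeta)$.

The pair $(0,1)$ gives $\oint g=0$. Hence $g=-3M\dot k$ for a periodic $c$-Lipschitz function $k$, and $\oint\langle p,\dot\eta\rangle=2\oint k\,\omega(\eta,\dot\xi)$ whenever $\oint\omega(\eta,\dot\xi)=0$. After adding a constant to $k$, this identity holds for all $\eta$. Therefore $p$ is Lipschitz and
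\begin{equation}\label{eq:p}
\dot p=k\dot\xi^\perp,\qquad\langle p,\dot\xi\rangle=1,\qquad\max\{|p_1|,|p_2|\}=1 .
\end{equation}

Let $P$ be the $8$-periodic anticlockwise arclength parametrization of the boundary of $[-1,1]^2$ with $P(0)=(1,1)$. Write $p=P(\theta)$ with $\theta:\R\to\R$ Lipschitz. Since $2\omega(P,P')=1$, we have $\dot\theta=2\omega(p,\dot p)=k$. In particular $|\ddot\theta|\le c$, and $\oint k=8m$ for some $m\in\Z$.

\emph{Step 2: $m=0$.} For $\beta\in\R$ consider the closed curve $\Pi=p-\beta\xi^\perp$. By \eqref{eq:p} we have $\dot\Pi=(k-\beta)\dot\xi^\perp$. Since $\xi$ is a null loop, we find
\[
L(\Pi)=\oint|k-\beta|,\qquad\oint\omega(\Pi,\dot\Pi)=4m-\beta .
\]
Any closed planar curve satisfies $|\oint x\,dy|\le\frac14\oint|dx|\oint|dy|\le L^2/16$. Hence
\begin{equation}\label{eq:pencil}
16\,|4m-\beta|\le\Big(\oint|k-\beta|\Big)^2 .
\end{equation}

Suppose that $m\ne0$, and let $\tilde k=(k-8m)\operatorname{sgn}m$. This function has mean zero and is $c$-Lipschitz on the circle, so its decreasing rearrangement $k^*$ on $[0,1]$ is $(c/2)$-Lipschitz. It follows that
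\[
\int_0^\tau k^*=\int_0^\tau\!\!\int_\tau^1\big(k^*(s)-k^*(t)\big)\,dt\,ds\le\frac c4\,\tau(1-\tau)\le\frac{64}3\,\tau(1-\tau).
\]
Consequently,
\[
\oint|\tilde k-8|=8+2\oint(\tilde k-8)_+\le8+2\max_{0\le\tau\le1}\Big(\frac{64}3\,\tau(1-\tau)-8\tau\Big)=\frac{73}6 .
\]
Take $\beta=8m+8\operatorname{sgn}m$ in \eqref{eq:pencil}. We obtain $192\le(73/6)^2<149$, which is absurd. Thus $m=0$ and $\theta$ is periodic.

\emph{Step 3: $c=256/3$.} A maximum point and a minimum point of $\theta$ are at distance at most $1/2$, and $\dot\theta$ vanishes at both. The oscillation of $\theta$ is thus at most $c/16<6$. A rotation of the plane by a multiple of $\pi/2$ shifts $\theta$ by an even integer, so we may assume that $-4<\theta<4$.

Write $\xi=(x,y)$, $L_x=\oint|\dot x|$ and $L_y=\oint|\dot y|$, so that $L_x+L_y=1$. By \eqref{eq:p}, almost everywhere, $p_1=\operatorname{sgn}\dot x$ where $\dot x\ne0$, and $p_2=\operatorname{sgn}\dot y$ where $\dot y\ne0$. Hence $\dot x<0$ only where $\theta\ge2$, while $\dot x\le0\le\dot y$ where $\theta>0$. Since $\xi$ is closed, these facts and their analogues for $\theta<0$ give
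\begin{gather*}
|\{\theta\ge2\}|\ge L_x/2,\qquad|\{\theta>0\}|\le1/2,\\
|\{\theta\le-2\}|\ge L_y/2,\qquad|\{\theta<0\}|\le1/2 .
\end{gather*}
Assume that $L_x\ge1/2$; in the other case we argue with $-\theta$. The function $\nu(t)=|\{\theta>t\}|$ then satisfies $1/4\le\nu\le1/2$ on $(0,2)$.

Almost every $t\in(0,2)$ is a regular value of $\theta$. For such $t$, let $(s_1,s_2)$ be a component of $\{\theta>t\}$. Then
\[
-\nu'(t)\ge\frac1{\dot\theta(s_1)}+\frac1{|\dot\theta(s_2)|}\ge\frac4{\dot\theta(s_1)-\dot\theta(s_2)}\ge\frac4{c\,\nu(t)} .
\]
Thus $-(\nu^2)'\ge8/c$ a.e. Since $\nu^2$ is nonincreasing, integration over $(0,2)$ gives
\[
\frac14-\frac1{16}\ge\frac{16}c .
\]
Hence $c\ge256/3$. We conclude that $c=256/3$ and $M=1/256$.

\emph{Step 4: the shape of $\xi$.} Equality holds throughout Step 3. Therefore $L_x=1/2$, the set $\{\theta>0\}$ is an interval of length $1/2$, and $\ddot\theta=-c$ on it. As $L_y=1/2$, the same applies to $-\theta$. After a shift of the parameter,
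\[
\theta(s)=\tfrac{128}3\,s\big(\tfrac12-s\big)=-\theta\big(s+\tfrac12\big),\qquad0\le s\le\tfrac12 .
\]
Let $e_1,e_2$ be the standard basis of $\R^2$. By \eqref{eq:p}, $\dot\xi$ takes the successive values $e_2,-e_1,e_2,e_1,-e_2,e_1$ on intervals of lengths $\frac18,\frac14,\frac18,\frac18,\frac14,\frac18$. This is an isometric copy of $\frac18\mathcal S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cryst}]
Let $M$ be the supremum of $\Fill/L^3$ over nonconstant null loops. By Proposition~\ref{p:sq}, $M\ge1/256$. By Corollary~\ref{c:lip} and the Ascoli--Arzel\`a theorem, $M$ is finite and attained. Let $\xi$ be any maximizer, normalized so that $\psi(\dot\xi)=1$. For every null loop $\xi+\eta$ with $\|\eta\|\le1$, estimate \eqref{eq:lip} gives
\[
M-ML(\xi+\eta)^3\le\Fill(\xi)-\Fill(\xi+\eta)\le E(\eta)+C\|\eta\|^2 .
\]
The theorem follows from Propositions~\ref{p:cr} and~\ref{p:sq}.
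\end{proof}

\section{Dehn functions}\label{s:dehn}

We prove the two statements of Theorem~\ref{thm:dehn} separately.

\subsection{The discrete Heisenberg group}
Let $\psi=\ell^1$. Identify $G$ with the subgroup of $\HH^1$ generated by $a=(e_1,0)$ and $b=(e_2,0)$, and put $h=aba^{-1}b^{-1}=(0,1)$. A word traces a lattice path in $\R^2$, and is trivial in $G$ exactly when this path is a null loop.

We use three standard facts.
\begin{itemize}
\item[(a)] Moving $h^j$ past a word $u$ costs at most $|j|\,|u|$ relators.
\item[(b)] A word of length $n$ representing $h^j$ can be transformed into $h^j$ with at most $Cn^3$ relators.
\item[(c)] The element $h^j$ is represented by a word of length at most $C\sqrt{|j|}$.
\end{itemize}
Fact (a) is immediate from \eqref{eq:pres}. For (b), sort the letters by at most $n^2$ transpositions; each creates a conjugate of $h^{\pm1}$, which is moved to the front by (a). Fact (c) follows from $[a^r,b^s]=h^{rs}$.

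\begin{proof}[Proof of Theorem~\ref{thm:dehn} for $\delta_G$]
\emph{Lower bound.} We use the central extension argument of \cite{Ge92,BMS93} in its planar form. On trivial words, the functional $I$ in \eqref{eq:I} is additive. It is invariant under conjugation because the winding number has integral zero, and $|I|=1$ on both relators. Hence $\Area\ge|I|$. The word tracing $\lfloor n/8\rfloor\mathcal S$ shows that $\delta_G(n)\ge2\lfloor n/8\rfloor^3$.

\emph{Upper bound.} Let $M=\limsup\delta_G(n)/n^3$. By the lower bound and (b), $1/256\le M<\infty$. Along a sequence of even integers $n$, choose trivial words $w_n$ with $\Area(w_n)/n^3\to M$. Inserting pairs $aa^{-1}$, we may assume that $|w_n|=n$. Along a subsequence, their paths, rescaled by $1/n$ and parametrized with unit speed, converge uniformly to a null loop $\xi$ with $\psi(\dot\xi)\le1$. We show that $\xi$ satisfies the hypotheses of Proposition~\ref{p:cr}.

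Let $\xi'=\xi+\eta$ be a null loop with $\|\eta\|\le1$, and let $\zeta$ realize $E(\eta)$. Choose lattice points nearest to $n\xi'(i/\lfloor\sqrt n\rfloor)$, $i=0,\dots,\lfloor\sqrt n\rfloor$, and join them by monotone lattice paths to form a closed path. Its signed area is $o(n^2)$. By (c), appending a word of length $o(n)$ makes it a trivial word $w_n'$. The rescaled paths of $w_n'$ converge uniformly to $\xi'$, and $|w_n'|\le nL(\xi')+o(n)$. In particular,
\begin{equation}\label{eq:wn}
\limsup\Area(w_n')/n^3\le ML(\xi')^3 .
\end{equation}

Fix an integer $N\ge1$ and cut both words at the parameters $i/N$:
\[
w_n=u_1\cdots u_N,\qquad w_n'=u_1'\cdots u_N',
\]
with $|u_i|\le n/N+o(n)$ and $|u_i'|\le2n/N+o(n)$. Choose $g_0\in G$, depending on $n$, whose image under $(\xi,z)\mapsto(\xi/n,z/n^2)$ tends to $(\eta(0),\zeta(0))$. Write
\[
g_i:=(u_1\cdots u_i)^{-1}g_0\,u_1'\cdots u_i'=h^{j_i}v_i,
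\]
where $v_i$ has the form $a^rb^s$. Then $j_N=j_0$ and $v_N=v_0$. The rescaled $g_i$ tend to $(\eta(i/N),\zeta(i/N))$ by the formula for $\dot\zeta$ in Lemma~\ref{l:interp}. Therefore
\[
|v_i|\le n\|\eta\|+o(n),\qquad|j_i|\le n^2\big(|\zeta(i/N)|+\|\eta\|^2\big)+o(n^2).
\]

The word $v_{i-1}u_i'v_i^{-1}u_i^{-1}$ represents $h^{j_i-j_{i-1}}$. By (b) and then (a), we can transform
\[
h^{j_{i-1}}v_{i-1}u_i'\quad\text{into}\quad h^{j_i}u_iv_i,\quad\text{and then into}\quad u_ih^{j_i}v_i,
\]
using at most $Cn^3(1/N+\|\eta\|)^3+|j_i|\,|u_i|+o(n^3)$ relators. Doing this for $i=1,\dots,N$ transforms $h^{j_0}v_0w_n'$ into $w_nh^{j_0}v_0$. Since $\Area$ is invariant under conjugation, $\Area(w_n)-\Area(w_n')$ is at most the total cost. Dividing by $n^3$ and using \eqref{eq:wn}, we get
\[
M\le ML(\xi+\eta)^3+\frac1N\sum_{i=1}^N|\zeta(i/N)|+\|\eta\|^2+CN\Big(\frac1N+\|\eta\|\Big)^3 .
\]

For $\eta=0$, letting $N\to\infty$ gives $L(\xi)\ge1$, so $\psi(\dot\xi)=1$ a.e. For $\eta\ne0$, take $N=\lceil1/\|\eta\|\rceil$. Since $\dot\zeta=O(\|\eta\|)$, the Riemann sum is $E(\eta)+O(\|\eta\|^2)$, and \eqref{eq:qmin} follows. Proposition~\ref{p:cr} now gives $M=1/256$.
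\end{proof}

\subsection{The Riemannian Heisenberg group}
Let $\psi$ be the Euclidean norm.

\begin{proof}[Proof of Theorem~\ref{thm:dehn} for $\delta_{\rm Nil}$]
The Riemannian area element of a surface $u=(\xi,z)$ is
\[
\Big(|\Theta(u_t)\xi_s-\Theta(u_s)\xi_t|^2+4\,\omega(\xi_s,\xi_t)^2\Big)^{1/2}.
\]
It dominates the horizontal one, so Proposition~\ref{p:lem} gives $\delta_{\rm Nil}(L)\ge L^3/(36\varpi^2)$ for all $L$.

Conversely, take loops of Riemannian length at most $L_j\to\infty$, based at the origin and parametrized with constant speed on $\R/\Z$. Their images $\gamma_j=(\xi_j,z_j)$ under $(\xi,z)\mapsto(\xi/L_j,z/L_j^2)$ satisfy
\[
|\dot\xi_j|\le1,\qquad|\Theta(\dot\gamma_j)|\le1/L_j .
\]
A subsequence converges uniformly to a closed horizontal curve $\gamma$ with $L(\gamma)\le1$.

Let $u$ be a Lipschitz disc spanning $\gamma$, and attach to it the annulus of Lemma~\ref{l:interp} between $\gamma$ and $\gamma_j$. By \eqref{eq:interp}, the horizontal area of the annulus tends to zero. The integrals of $|\omega(\xi_s,\xi_t)|$ over the resulting discs are bounded. After dilating back by $L_j$, these discs span the original loops and have Riemannian area at most $L_j^3(\cA(u)+o(1))+O(L_j^2)$. Taking the infimum over $u$ and applying Theorem~\ref{thm:main} to $\gamma$, we obtain $\limsup\delta_{\rm Nil}(L)/L^3\le1/(36\varpi^2)$.
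\end{proof}

\begin{thebibliography}{99}

\bibitem{All98} D.~Allcock, \emph{An isoperimetric inequality for the Heisenberg groups}, Geom. Funct. Anal. 8 (1998).

\bibitem{Alm86} F.~Almgren, \emph{Optimal isoperimetric inequalities}, Indiana Univ. Math. J. 35 (1986).

\bibitem{BSV07} V.~Barone Adesi, F.~Serra Cassano, D.~Vittone, \emph{The Bernstein problem for intrinsic graphs in Heisenberg groups and calibrations}, Calc. Var. Partial Differential Equations 30 (2007).

\bibitem{BMS93} G.~Baumslag, C.~F.~Miller III, H.~Short, \emph{Isoperimetric inequalities and the homology of groups}, Invent. Math. 113 (1993).

\bibitem{CKL1} W.-C.~Chen, W.-T.~Kao, C.-K.~Lien, \emph{The sharp isoperimetric inequality in the first Heisenberg group}, arXiv:2610.07632.

\bibitem{CKL2} W.-C.~Chen, W.-T.~Kao, C.-K.~Lien, \emph{The isoperimetric inequality in higher-dimensional Heisenberg groups}, arXiv:2610.03905.

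\bibitem{E92} D.~B.~A.~Epstein, J.~W.~Cannon, D.~F.~Holt, S.~V.~F.~Levy, M.~S.~Paterson, W.~P.~Thurston, \emph{Word Processing in Groups}, Jones and Bartlett, 1992.

\bibitem{FMRS} V.~Franceschi, R.~Monti, A.~Righini, M.~Sigalotti, \emph{The isoperimetric problem for regular and crystalline norms in $\HH^1$}, arXiv:2007.11384.

\bibitem{Ge92} S.~M.~Gersten, \emph{Dehn functions and $l_1$-norms of finite presentations}, in: Algorithms and Classification in Combinatorial Group Theory, MSRI Publ. 23, Springer, 1992.

\bibitem{Go99} W.~M.~Goldman, \emph{Complex Hyperbolic Geometry}, Oxford University Press, 1999.

\bibitem{Gr96} M.~Gromov, \emph{Carnot--Carath\'eodory spaces seen from within}, in: Sub-Riemannian Geometry, Progr. Math. 144, Birkh\"auser, 1996.

\bibitem{Mu} M.~Mukherjee, \emph{Sharp isoperimetry in groups of polynomial growth}, arXiv:2611.09443.

\bibitem{P82} P.~Pansu, \emph{Une in\'egalit\'e isop\'erim\'etrique sur le groupe de Heisenberg}, C. R. Acad. Sci. Paris S\'er. I Math. 295 (1982).

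\bibitem{Pa04} S.~D.~Pauls, \emph{Minimal surfaces in the Heisenberg group}, Geom. Dedicata 104 (2004).

\bibitem{PR} J.~Pozuelo, M.~Ritor\'e, \emph{Pansu--Wulff shapes in $\HH^1$}, arXiv:2007.04683.

\bibitem{RR08} M.~Ritor\'e, C.~Rosales, \emph{Area-stationary surfaces in the Heisenberg group $\HH^1$}, Adv. Math. 219 (2008).

\bibitem{Y} R.~Young, \emph{High-dimensional fillings in Heisenberg groups}, arXiv:1006.1636.

\end{thebibliography}

\end{document}
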